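\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nl}{\mathcal{N}}
\newcommand{\z}{\mathbf{z}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\newtheorem{theo}{\sc{Theorem}}[section]
\newtheorem{lemm}[theo]{\sc{Lemma}}

\begin{document}

\title[Amplitude in the Kuramoto--Sivashinsky Equation]{Sharp Estimates for the Amplitude in the Kuramoto--Sivashinsky Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study zero mean solutions of the equation
$$
u_t+uu_x+u_{xx}+u_{xxxx}=0,\quad x\in\R/L\Z,
$$
for large $L$. It has long been expected that their amplitude on the global attractor is bounded independently of $L$. We show that this is false and find the true order of growth: the largest value of $|u|$ on the attractor lies between two constant multiples of $\log L$.

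The upper bound holds for every solution at all times $t\geq L+2$, and comes from a one-sided estimate of Kruzhkov type. The lower bound is attained by slow modulations of a small cellular steady state.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The Kuramoto--Sivashinsky equation
\begin{equation}\label{KS}
u_t+uu_x+u_{xx}+u_{xxxx}=0,\quad x\in\R/L\Z,\quad \int_0^L u\,dx=0,
\end{equation}
is a standard model of space-time chaos. In simulations, the local behaviour of its solutions does not depend on $L$ once $L$ is large. This has led to a group of conjectures known as extensivity \cite{PPP,WH,Wit,GF}. The strongest of them concerning the size of solutions says that $|u|$ is bounded on the global attractor by a constant independent of $L$. Michelson \cite{Mic} proved such a bound for steady states.

For general solutions, most work deals with the $L_2$ norm at large times, whose conjectured order is $L^{1/2}$. Nicolaenko, Scheurer and Temam \cite{NST} obtained $O(L^{5/2})$ for odd solutions. The symmetry assumption was removed in \cite{CEES,Goo}, and the bound was improved to $O(L^{8/5})$ in \cite{CEES}, to $O(L^{3/2})$ in \cite{BG} and to $o(L^{3/2})$ in \cite{GO}. Recently Ingimarson, Kukavica and Xu \cite{IKX} lowered the exponent to $5/6$. Otto \cite{Ott} and Goldman, Josien and Otto \cite{GJO} bounded space-time averages of some derivatives of $u$ by powers of $\log L$. As far as we know, the published upper bounds for $\max|u|$ are all powers of $L$, and no lower bound growing with $L$ has been found.

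Here we prove that the maximal amplitude on the attractor is of order exactly $\log L$.

Our starting point is Boritchev's work on Burgers turbulence \cite{Bor}. There, Kruzhkov's maximum principle \cite{Kru} gives a one-sided bound for $u_x$ which depends neither on the initial condition nor on the viscosity, and the vanishing of the mean turns it into two-sided bounds. Equation (\ref{KS}) has no maximum principle. In Section~\ref{upper} we show that the argument can still be carried out, by maximising a weighted local energy instead of a pointwise quantity. The outcome is a one-sided bound for second differences of the regularised primitive of $u$. Turning it into a two-sided bound costs a constant for each dyadic scale, whence $\log L$. The view of (\ref{KS}) as a perturbation of the inviscid Burgers equation is due to Giacomelli and Otto \cite{GO}. The coercive quartic term which we use is a form of the compensated compactness identity by which \cite{DOW,LO} relate the energy inequality to viscosity solutions.

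In Sections~\ref{cells}--\ref{lower} we show that the logarithm is really present. The mechanism is as follows. Slow modulations of a cellular steady state are described by the change $g$ of the local wavelength and the local mean velocity $U$. For cells of small amplitude they formally satisfy the Cauchy--Riemann system
\begin{equation}\label{CR}
g_t=U_y,\quad U_t=-c^2g_y,
\end{equation}
a case of the phase dynamics of Frisch, She and Thual \cite{FST}. By Galilean invariance, this description requires $g$ to be small but puts no restriction on the size of $U$. The conjugate function of a small step has a logarithmic singularity, so $U$ can be large.

To make this rigorous we use coordinates which follow the cells, as in \cite{DSSS}, and exponential Fourier weights, as is usual for ill-posed modulation equations \cite{DS}. However, we solve a boundary value problem in the half-plane $t\leq0$ rather than a Cauchy problem. This is made possible by a gap in the Bloch spectrum of the cells. We were led to look for such solutions by the logarithmic growth of velocities which Khanin, Khmelev and Sobolevskii \cite{KKS} found for Hamilton--Jacobi equations with a bounded external potential.

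\section{Notation and setup}\label{nota}

\subsection{Solutions and the attractor}
We write $|v|_p$ for the $L_p$ norm over one period, and $\osc v=\max v-\min v$. Equation (\ref{KS}) is globally well-posed for zero mean data in $L_2$, and its solutions are smooth for positive times. It has a compact global attractor $\A_L$, which consists of the values of all solutions defined and bounded for $t\in\R$ \cite{CEES,Goo,Tem}.

A smooth solution $u$ has an $L$-periodic primitive $\varphi$ satisfying
\begin{equation}\label{HJ}
\varphi_t+\tfrac12\varphi_x^2+\varphi_{xx}+\varphi_{xxxx}=0.
\end{equation}

\subsection{The Hopf--Lax operator}
For a continuous periodic $f$ and $\tau,r>0$, we put
\begin{align*}
S_\tau f(x)&=\min_{x'\in\R}\Big(f(x')+\frac{(x-x')^2}{2\tau}\Big),\\
\Delta_rf(x)&=f(x+r)-2f(x)+f(x-r).
\end{align*}
The function $S_\tau f$ is Lipschitz. Since it is a minimum of parabolas,
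\begin{equation}\label{semi}
\Delta_rS_\tau f\leq r^2/\tau.
\end{equation}

\subsection{Agreements}
We assume that $L\geq3$. Constants $C$ are positive and depend neither on $L$ nor on the solution. We write $X\lesssim Y$ for $X\leq CY$, and $X\sim Y$ for $Y\lesssim X\lesssim Y$. The notation introduced in Section~\ref{upper} is local to that section.

\section{Main results}\label{results}

\begin{theo}\label{main}
For all sufficiently large $L$,
$$
\max_{u\in\A_L}|u|_\infty\sim\log L.
$$
\end{theo}

This follows at once from the next two statements.

\begin{theo}\label{up}
Every smooth solution of (\ref{KS}) defined for $t\geq0$ satisfies
$$
|u(t)|_\infty\lesssim\log L,\quad t\geq L+2.
$$
\end{theo}

\begin{theo}\label{low}
For all sufficiently large $L$, there is a solution of (\ref{KS}), defined and bounded for $t\in\R$, such that
$$
\limsup_{t\to-\infty}|u(t)|_\infty\leq1,\qquad |u(0)|_\infty\gtrsim\log L.
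$$
\end{theo}

Theorem~\ref{up} rests on a comparison with the inviscid equation which is uniform in $L$ and in the initial condition.

\begin{theo}\label{comp}
For every smooth periodic solution of (\ref{HJ}) defined for $t\geq0$,
$$
|S_\tau\varphi(t)-S_{\tau+t-s}\varphi(s)|_\infty\lesssim1+\tau^{-1/2}+t-s,\quad 1\leq s\leq t,\ \tau>0.
$$
\end{theo}

Two related questions are not settled here. Theorem~\ref{up} gives $|u(t)|_2\lesssim L^{1/2}\log L$, and we do not decide whether this logarithm is needed. Also, Theorem~\ref{low} excludes an absorbing ball in $L_\infty$ of radius independent of $L$, but it does not say that a single trajectory reaches the height $\log L$ infinitely often.

\section{Upper estimates}\label{upper}

\subsection{A substitute for the maximum principle}
Fix a smooth periodic solution $\varphi$ of (\ref{HJ}), a time $T>0$ and a point $x_*\in\R$. For $0<t<T$, put
\begin{gather*}
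P(t,x)=-\frac{(x-x_*)^2}{2(T-t)},\qquad m(t)=\min_x(\varphi-P)=S_{T-t}\varphi(t)(x_*),\\
R(t)=\Big(1+\frac1t+\frac1{T-t}\Big)^{-1/4}.
\end{gather*}
Then $P_t+P_x^2/2=0$, $R\leq1$ and $|R^3\dot R|\leq1/4$.

Let $H\geq1$ be a large absolute constant. Until it is fixed in Lemma~\ref{speed}, constants $C$ do not depend on $H$. Let $G$ be a primitive of $H^{3/2}R^{-6}$, and define
$$
Q(t)=\min_{0<s\leq t}(m(s)-G(s)),\qquad \psi=\varphi-P-G-Q.
$$
The minimum is attained, since $G(0+)=-\infty$. The function $Q$ is locally Lipschitz and nonincreasing, and $\psi\geq0$. We call $t$ a \textit{contact time} if $\min\psi(t)=0$. On an interval with no contact time in its interior, $Q$ is constant.

A \textit{ray} is a straight line $x=\gamma(t)$ with $\gamma(T)=x_*$; it satisfies $\dot\gamma=P_x(t,\gamma)$. For a ray $\gamma$ and a number $h\geq H$, put
$$
z(t,\xi)=h+R^2\psi(t,\gamma(t)+R\xi),\qquad f=h/z\in(0,1],\qquad q=z_\xi/z.
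$$
By (\ref{HJ}), for almost every $t$ we have
\begin{align}\nonumber
R^4z_t={}&-\tfrac12z_\xi^2-(z_{\xi\xi\xi}+R^2z_\xi)_\xi\\ \label{zeq}
&+\alpha_1\xi z_\xi+\alpha_2(z-h)+\alpha_3-H^{3/2}-R^6\dot Q.
\end{align}
Here $\alpha_1=R^3\dot R+R^4/(T-t)$, $\alpha_2=2R^3\dot R$ and $\alpha_3=R^6/(T-t)$, so that $|\alpha_i|\leq2$. The quantity which we maximise is
$$
\En(t,h,\gamma)=\int_\R\rho f_\xi^2\,d\xi=\int_\R\rho\,h^2z^{-4}z_\xi^2\,d\xi,\qquad \rho(\xi)=\frac1{\pi(1+\xi^2)}.
$$

\begin{lemm}\label{harnack}
Assume that at some time $t$ we have $\En\leq2$ for all rays and all $h\geq H$. Then at this time, for all rays, all $h\geq H$ and every interval $I$ of length $1$,
$$
\int_Iq^2\,d\xi\leq C,\qquad \max_Iz\leq C\min_Iz.
$$
\end{lemm}

\textbf{Proof.} Fix $\xi_1$, and let $h_1=z(\xi_1)\geq H$ and $f_1=h_1/(h_1+z-h)$. Then $f_1(\xi_1)\geq1/2$. We use the assumption for $h_1$ and the ray through the point corresponding to $\xi_1$. It shows that the integral of $(f_1)_\xi^2$ over $[\xi_1-1,\xi_1+1]$ is at most $4\pi$.

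Hence $|f_1-f_1(\xi_1)|\leq1/10$ for $|\xi-\xi_1|\leq(400\pi)^{-1}$. On this interval,
$$
|z-h_1|=h_1|1/f_1-1/f_1(\xi_1)|\leq h_1/2,
$$
and so $|q|\leq2|(f_1)_\xi|/f_1^2\leq13|(f_1)_\xi|$. Covering $I$ by such intervals, we get the first inequality. The second follows since $q=(\log z)_\xi$. \qed

\begin{lemm}\label{key}
If $H$ is large enough, then $\En<2$ for all $t\in(0,T)$, all $h\geq H$ and all rays.
\end{lemm}

\textbf{Proof.} Fix $T'<T$. For $t\leq T'$, the function $\psi$ is nonnegative and $\psi_{xx}$ is bounded. Thus $\psi_x^2\leq K\psi$ with $K$ depending on $\varphi,T,T'$, and $\En\leq KR^4\int\rho/z$. This bound tends to $0$ if $t\to0$, $h\to\infty$ or $|\gamma(t)|\to\infty$. Therefore the set where $t\leq T'$ and $\En\geq2$ is compact.

Suppose that it is not empty, and take a point $(t_1,h,\gamma)$ in it with minimal $t_1$. At this point $\En=2$, and Lemma~\ref{harnack} applies at time $t_1$. For $t\leq t_1$, replace $Q(t)$ by the constant $Q(t_1)$. This increases $z$ without changing $z_\xi$, so it decreases $\En$. After this replacement, (\ref{zeq}) holds with $\dot Q=0$, and $\partial_t\En\geq0$ at $t_1$.

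We now estimate the contribution of each term of (\ref{zeq}) to $R^4\partial_t\En$. Put $\omega=\rho f^2$ and $\theta=\rho'/\rho$, so that $|\theta|\leq1$, $|\theta'|\leq2$ and $|\xi\theta|\leq2$. The variational derivative of $\En$ with respect to $z$ is
$$
V=-2\,\frac\omega z\,(q_\xi+\theta q-q^2).
$$
Since $z$ grows quadratically, integrations by parts give no boundary terms.

\textit{The nonlinear term.} We have $\omega z=h\rho f$ and $(\omega z)_\xi=\omega z(\theta-q)$. Using $|q|^3\leq(3q^4+1)/4$, we get
\begin{align*}
-\frac12\int Vz_\xi^2&=\int\omega z\,q^2(q_\xi+\theta q-q^2)=\frac{2h}3\int\rho f(\theta q^3-q^4)\\
&\leq\frac h6\int\rho f(1-q^4)\leq\frac h6(1-\En^2)=-\frac h2.
\end{align*}
The last inequality holds because $\int\rho=1$ and $f\leq1$, so that $\En^2\leq\int\rho f^4q^4\leq\int\rho fq^4$.

\textit{The terms of order two and four.} Since $z_{\xi\xi\xi}/z=q_{\xi\xi}+3qq_\xi+q^3$ and $(\omega/z)_\xi=(\theta-3q)\omega/z$, their contribution is
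$$
\int V_\xi\,(z_{\xi\xi\xi}+R^2z_\xi)=-2\int\omega\,(q_{\xi\xi}+A)(q_{\xi\xi}+B),
$$
where $|A|+|B|\leq C((1+|q|)|q_\xi|+1+|q|^3)$. This is at most
\begin{equation}\label{lin}
\int\omega\Big(-q_{\xi\xi}^2+C\big((1+q^2)q_\xi^2+1+q^6\big)\Big).
\end{equation}
Let $I$ be a unit interval and $d^2=1+\int_Iq_{\xi\xi}^2$. By Lemma~\ref{harnack} and the Gagliardo--Nirenberg inequality, $\max_I|q|\leq Cd^{1/4}$ and $\int_Iq_\xi^2\leq Cd$. Moreover, $\max_I\omega\leq C\min_I\omega$. So the part of (\ref{lin}) coming from $I$ is at most
$$
(-d^2+Cd^{3/2})\min_I\omega\leq C\int_I\rho.
$$
Summing over a partition of $\R$, we see that (\ref{lin}) is at most $C$.

\textit{The remaining terms.} The term $\alpha_1\xi z_\xi$ gives $\alpha_1\int(\rho-\xi\rho')f_\xi^2\leq6\En$. Differentiating $z^{-4}z_\xi^2$ directly and using $z\geq h\geq H$, we find that the other terms give at most $(C+4H^{1/2})\En$.

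Altogether, $0\leq R^4\partial_t\En\leq-H/2+C+8H^{1/2}$. For large $H$ this is a contradiction. \qed

\subsection{Comparison with the inviscid equation}
From now on, the conclusion of Lemma~\ref{harnack} is available at all times.

\begin{lemm}\label{speed}
For a suitable absolute constant $H$ and $0<s\leq t<T$,
$$
\min\psi(t)\lesssim R(t)^{-2},\qquad Q(s)-Q(t)\lesssim R(t)^{-2}+\int_s^tR^{-6}.
$$
\end{lemm}

\textbf{Proof.} Let a prime denote the derivative in the time variable $\vartheta=\int R^{-4}dt$. Then $|R'/R|\leq1/4$. Take a smooth $\chi\geq0$ supported in $[-1,1]$ with $\int\chi=1$. For $h=H$ and a given ray, put $Z=\int\chi z\,d\xi\geq H$. We multiply (\ref{zeq}) by $\chi$, integrate the linear terms by parts and use Lemma~\ref{harnack}. This gives
\begin{equation}\label{Zeq}
-C_0Z^2\leq Z'+H^{3/2}+R^2Q'\leq C_0Z.
\end{equation}
If $t_0$ is a contact time and the ray passes through a zero of $\psi(t_0)$, then Lemma~\ref{harnack} also gives $Z(t_0)\leq C_1H$. We fix $H$ so that Lemma~\ref{key} holds and $H^{1/2}>C_0C_1$.

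Let $t_0$ be the last contact time not exceeding $t$, and choose the ray as above. On $[t_0,t]$ we have $Q'=0$, so $Z'<0$ whenever $Z\leq C_1H$. Hence $R(t)^2\min\psi(t)\leq Z(t)\leq C_1H$, which is the first assertion.

Now let $t_0$ be any contact time. With the corresponding ray, consider for earlier times the function
$$
\tilde Z=Z+R^2(Q-Q(t_0))\geq Z.
$$
By (\ref{Zeq}), $\tilde Z'\geq-C\tilde Z^2$. Therefore $\tilde Z\leq2C_1H$ on a $\vartheta$-interval which ends at $t_0$ and whose length is an absolute constant $\delta\in(0,1]$.

It follows that on any $\vartheta$-interval of length at most $\delta$, the function $Q$ decreases by $O(R^{-2})$. Indeed, it suffices to take for $t_0$ the last contact time in this interval, if there is one. Summing over such intervals and using $R^{-2}d\vartheta=R^{-6}dt$, we get the second assertion. \qed

\medskip
\textbf{Proof of Theorem~\ref{comp}.} Take $T=t+\tau$. At the point $x_*$, the difference to be estimated is $m(t)-m(s)$. Since $m=G+Q+\min\psi$, Lemma~\ref{speed} gives
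$$
|m(t)-m(s)|\lesssim R(s)^{-2}+R(t)^{-2}+\int_s^tR^{-6}.
$$
It remains to use that $R(t')^{-4}\leq2+(T-t')^{-1}$ for $t'\geq1$. \qed

\subsection{Proof of Theorem~\ref{up}}
Put $\ell=\log L\geq1$ and $\tau=\ell^{-4/3}$. Let $t\geq L+1$ and $\Phi=S_\tau\varphi(t)$. We apply (\ref{semi}) to $\Phi$ itself and, through Theorem~\ref{comp} with $s=t-r$, to $S_{\tau+r}\varphi(t-r)$. This yields the one-sided estimate
\begin{equation}\label{one}
\Delta_r\Phi\leq C\min\big(r^2/\tau,\ r+\tau^{-1/2}\big),\quad 0<r\leq L.
\end{equation}

Consider the slopes $\sigma_r(x)=(\Phi(x+r)-\Phi(x))/r$. They satisfy
$$
\sigma_{2r}(x)-\sigma_r(x)=\Delta_r\Phi(x+r)/(2r).
$$
Since $u$ has zero mean, $\Phi$ is periodic and $\sigma_L=0$. Summing (\ref{one}) over $r=2^{-j}L$, $j\geq1$, we get almost everywhere
$$
-\Phi_x\leq C\sum_{r<\tau^{1/4}}\frac r\tau+C\sum_{r\geq\tau^{1/4}}\Big(1+\frac{\tau^{-1/2}}r\Big)\lesssim\tau^{-3/4}+\log L\lesssim\ell.
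$$
The same argument applies to $\Phi(-x)$. Thus $|\Phi_x|\lesssim\ell$.

Fix $x_*$, take $T=t+\tau$, and let $x_1$ be a minimiser in the definition of $\Phi(x_*)$. A parabola with slope $(x_*-x_1)/\tau$ touches $\Phi$ from above at $x_*$. Hence $|x_*-x_1|\lesssim\tau\ell=r_0$, where $r_0=\tau^{1/4}\sim R(t)$.

By Lemma~\ref{speed}, $\psi(t,x_1)\lesssim r_0^{-2}$. We apply Lemma~\ref{harnack} with $h=H$ on a bounded number of adjacent intervals, starting from $x_1$. It shows that the integral of $\psi_x^2$ over $[x_*-r_0,x_*+r_0]$ is $O(r_0^{-5})$. On this interval, $|u-\psi_x|=|P_x|\leq r_0^{-3}=\ell$. Therefore
\begin{equation}\label{loc}
\frac1{r_0}\int_{x_*-r_0}^{x_*+r_0}u^2(t,x)\,dx\lesssim\ell^2,\quad x_*\in\R,\ t\geq L+1.
\end{equation}

Finally, let $t\geq L+2$. The function $\tilde u(s,\xi)=\ell^{-1}u(t-\tau+\tau s,r_0\xi)$ solves
$$
\tilde u_s+\tilde u_{\xi\xi\xi\xi}=-\tfrac12(\tilde u^2)_\xi-r_0^2\tilde u_{\xi\xi}.
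$$
By (\ref{loc}), for $s\in[0,1]$ the integrals of $\tilde u^2$ over unit intervals are $O(1)$. The kernel of $e^{-\partial^4}$ is a Schwartz function, so
$$
|\partial^je^{-s\partial^4}v|_\infty\lesssim s^{-(j+1)/4}\sup_\xi\int_\xi^{\xi+1}|v|,\quad 0<s\leq1,\ j=0,1,2.
$$
These singularities are integrable in $s$, and Duhamel's formula gives $|\tilde u(1)|_\infty\lesssim1$. \qed

\section{Cellular solutions and their spectrum}\label{cells}

\subsection{Small cells}
Let $\T=\R/2\pi\Z$, and let $\langle\cdot\rangle$ be the mean value over $\T$. A function $\bar u(kx)$, with $\bar u$ defined on $\T$, is a steady state if
\begin{equation}\label{ode}
k\bar u\bar u'+k^2\bar u''+k^4\bar u''''=0.
\end{equation}
In the space of odd functions in $H^5(\T)$, a simple eigenvalue crosses zero at $k=1$. Bifurcation from it \cite{CR} gives a branch $(k,\bar u)$ parametrised by the coefficient $a$ of $\sin y$. The branch is analytic, since the equation is. The modes $\sin2y$ and $\sin y$ of (\ref{ode}) give
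\begin{equation}\label{exp}
\bar u=a\sin y-\frac{a^2}{24}\sin2y+O(a^3),\qquad k=1-\frac{a^2}{96}+O(a^4).
\end{equation}
Changing the sign of $a$ shifts $\bar u$ by $\pi$ and preserves $k$.

Near a fixed small $a>0$, we can parametrise the branch by the wavelength. Let $v(\cdot,g)$ be the odd solution with wavenumber $(k^{-1}+g)^{-1}$. It is analytic in $g$ near $0$, and $v(\cdot,0)=\bar u$. By (\ref{exp}),
\begin{equation}\label{c}
c^2:=k\,\partial_g\langle v^2/2\rangle\big|_{g=0}=24+O(a^2).
\end{equation}

\subsection{A spectral gap}
The linearisation at $\bar u$ is
$$
\Lop w=-k(\bar uw)_y-k^2w_{yy}-k^4w_{yyyy}.
$$
For $|\kappa|\leq1/2$, the Bloch operators $\Lop_\kappa=e^{-i\kappa y}\Lop e^{i\kappa y}$ act in $L_2(\T)$ with domain $H^4(\T)$. They are uniformly sectorial and have compact resolvents. Note that $\Lop_0\bar u'=0$ and $\Lop_01=-k\bar u'$. From now on,
$$
\mu=3/8.
$$

\begin{lemm}\label{gap}
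For all sufficiently small $a>0$, the following holds.

(i) The only eigenvalue of $\Lop_0$ on the imaginary axis is $0$. Its generalised eigenspace is spanned by $1$ and $\bar u'$.

(ii) For $0<|\kappa|\leq1/2$, the operator $\Lop_\kappa$ has no eigenvalue on the line $\re\lambda=\mu|\kappa|$.
\end{lemm}

\textbf{Proof.} The reflection $y\mapsto-y$ conjugates $\Lop_\kappa$ to $\Lop_{-\kappa}$, so we may take $\kappa\geq0$. Put $\Lambda(\xi)=\xi^2-\xi^4$. In the basis $e^{iny}$, the entries of $\Lop_\kappa$ are
\begin{equation}\label{entries}
\Lambda(k(n+\kappa))\,\delta_{nm}-ik(n+\kappa)\,\hat{\bar u}(n-m).
\end{equation}

Suppose that along a sequence $a\to0$ there are eigenvalues $\lambda$ of $\Lop_\kappa$ with $\re\lambda=\mu\kappa$ and $(\lambda,\kappa)\neq(0,0)$. By sectoriality they are bounded, so we may assume that $(\lambda,\kappa)$ converges. The limit satisfies $\lambda=\Lambda(n+\kappa)=\mu\kappa$ for some $n$. For $0<\kappa<1/2$ this is impossible, since
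$$
\frac{\Lambda(\kappa)}\kappa=\kappa-\kappa^3<\frac38<(1-\kappa)^2(2-\kappa)=\frac{\Lambda(\kappa-1)}\kappa
$$
and the other values $\Lambda(n+\kappa)$ are negative. Two cases remain.

\textbf{Case $\kappa\to1/2$.} Write $\kappa=1/2-\eta$ and $\lambda=3/16+\lambda'$. We eliminate all modes except $n=0,-1$. By (\ref{exp}) and (\ref{entries}), the resulting Schur complement of $\Lop_\kappa-\lambda$ is
$$
\begin{pmatrix}-\eta/2&-a/4\\-a/4&\eta/2\end{pmatrix}-\lambda'+O(\eta^2+a^2).
$$
It is singular, and its first term is symmetric. Hence
$$
\lambda'=\pm\tfrac12\sqrt{\eta^2+a^2/4}+O(\eta^2+a^2).
$$
This contradicts $\re\lambda'=-3\eta/8$.

\textbf{Case $\kappa\to0$.} Now $\lambda\to0$. Put $\sigma=a^2/48$ and $\delta=|\lambda|+|\kappa|+\sigma$, and eliminate all modes except $n=1,0,-1$. The entry $(n,m)$ of the Schur complement is analytic in $(\lambda,\kappa,a)$, and has the parity of $n-m$ as a function of $a$. The row $n=0$ of (\ref{entries}) is divisible by $\kappa$. We divide the middle row by $a$ and multiply the middle column by $a$, and obtain
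$$
\begin{pmatrix}
-\lambda-\sigma-2\kappa&-24\sigma&\sigma\\
\kappa/2&-\lambda&-\kappa/2\\
\sigma&-24\sigma&-\lambda-\sigma+2\kappa
\end{pmatrix}+O(\delta^2).
$$
Here the diagonal term $-\sigma$ is the sum of $\sigma$, coming from $\Lambda(k)$, and of $-a^2/24$, coming from the modes $n=\pm2$. The determinant $\mathcal D$ is analytic in $(\lambda,\kappa,\sigma)$ and equals $-p+O(\delta^4)$, where
$$
p=\lambda(\lambda^2-4\kappa^2)+2\sigma(\lambda^2-24\kappa^2).
$$

By reflection, $\mathcal D$ is even in $\kappa$. The order of a zero of $\mathcal D$ in $\lambda$ is the algebraic multiplicity of the eigenvalue, so $\mathcal D=O(\lambda^2)$ for $\kappa=0$. Thus every monomial of $\mathcal D$ has degree at least $2$ in $(\lambda,\kappa)$, and
\begin{equation}\label{err}
|\mathcal D+p|\lesssim(|\lambda|^2+\kappa^2)\,\delta^2.
\end{equation}

We claim that for $\re\lambda=\mu\kappa$ and $\kappa,\sigma\geq0$,
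\begin{equation}\label{plow}
|p|\gtrsim(|\lambda|^2+\kappa^2)\,\delta.
\end{equation}
By homogeneity we may take $|\lambda|^2+\kappa^2=1$. By compactness, it then suffices to check that $p/(1+\sigma)\neq0$ for $\sigma\in[0,\infty]$. This is clear if $\sigma=\infty$ or $\kappa=0$. Otherwise $p\leq0$ at $\lambda=2\kappa$, so $p$ has a real root $\lambda_+\geq2\kappa$. The two other roots have sum $-2\sigma-\lambda_+<0$ and product $48\sigma\kappa^2/\lambda_+\geq0$, so their real parts are nonpositive. No root has real part $\mu\kappa$, and (\ref{plow}) follows.

For small $\delta$, the inequalities (\ref{err}) and (\ref{plow}) contradict $\mathcal D=0$. They also show that for $\kappa=0$, the zero of $\mathcal D$ at $\lambda=0$ has order exactly $2$. This completes the proof of (i) and (ii). \qed

\medskip
We now fix $a>0$ such that Lemma~\ref{gap} holds, $c>4$ and $\osc\bar u\leq1/2$. Let $E$ be the spectral subspace of $\Lop_0$ complementary to $1$ and $\bar u'$. It lies in the range of $\Lop_0$, which consists of derivatives. Hence the zero mean functions in $L_2(\T)$ form the space $\mathbb C\bar u'\oplus E$.

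\section{Lower estimates}\label{lower}

\subsection{Coordinates which follow the cells}
Let $N$ be the integer nearest to $kL/2\pi$. All functions below are defined for $t\leq0$ and $y\in\R/2\pi N\Z$. We look for a solution in the form
\begin{gather}\label{ans}
u(t,X(t,y))=\mathsf u(t,y):=U+v(y,g)+w,\\ \nonumber
X_y=k^{-1}+g,\qquad X_t=U-b,
\end{gather}
with four unknown functions $g,U,b,w$. The map $X$ exists if
\begin{equation}\label{E1}
g_t-U_y+b_y=0.
\end{equation}
With $D=(k^{-1}+g)^{-1}\partial_y$, the equation in (\ref{KS}) becomes
\begin{equation}\label{E2}
U_t+v_gg_t+w_t+(b+v+w)D\mathsf u+D^2\mathsf u+D^4\mathsf u=0.
\end{equation}
The function $U$ enters (\ref{E1}--\ref{E2}) only through its derivatives.

We expand (\ref{E2}). The terms which contain none of $U,b,w$ and no derivative of $g$ cancel, because $v(\cdot,g)$ is a steady state. Apart from $U_t+w_t$, what remains is a polynomial without constant term in
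\begin{equation}\label{list1}
g_t,\quad b,\quad w,\quad \partial_y^jg,\quad \partial_y^jU,\quad \partial_y^jw\qquad(1\leq j\leq4).
\end{equation}
Its coefficients $\alpha(y,g)$ are analytic in $g$ with values in $C(\T)$. We keep on the left the terms of degree one, with coefficients frozen at $g=0$:
\begin{equation}\label{E3}
U_t+w_t-\Lop w+k\bar u'b+A_0g_t+\sum_{j=1}^4\big(A_j\partial_y^jg+B_j\partial_y^jU\big)=\Nl.
\end{equation}
Here $A_j,B_j\in C(\T)$, $A_0=v_g(\cdot,0)$ and $B_1=k\bar u$. The coefficient $A_1$ is the sum of $k\bar uA_0$ and a linear combination of derivatives of $v$, all of which have zero mean. Thus by (\ref{c}),
\begin{equation}\label{means}
\langle A_0\rangle=\langle B_1\rangle=0,\qquad \langle A_1\rangle=c^2.
\end{equation}
By inspection of (\ref{E2}), $\Nl$ is a finite sum of terms
\begin{equation}\label{terms}
\alpha(y,g)\,m_1\cdots m_l\,\zeta,\quad l\geq1,
\end{equation}
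where $\zeta$ belongs to the list (\ref{list1}) and each $m_i$ belongs to the list
\begin{equation}\label{list2}
g,\quad \partial_y^jg\ \ (1\leq j\leq4),\quad U_y,\quad w,\quad w_y.
\end{equation}

\subsection{Function spaces}
We write
$$
f=\sum_{\xi\in N^{-1}\Z}\hat f(\xi)e^{i\xi y}=\sum_\kappa e^{i\kappa y}f_\kappa(y),
$$
where $\kappa\in N^{-1}\Z\cap(-1/2,1/2]$ and the \textit{fibres} $f_\kappa$ are functions on $\T$. Let $[\xi]$ be the distance from $\xi$ to $\Z$. We put
\begin{gather*}
W(t,\xi)=(1+|t|[\xi])\,e^{\mu|t|[\xi]},\\
\|f\|_t^2=N\sum_\xi W(t,\xi)^2|\hat f(\xi)|^2=N\sum_\kappa W(t,\kappa)^2\langle|f_\kappa|^2\rangle.
\end{gather*}
The weight is even in $\xi$ and satisfies
\begin{equation}\label{W}
W(t,\xi+\eta)\leq W(t,\xi)W(t,\eta),\quad |W_t|\leq2[\xi]W,\quad W\leq e^{2|t|[\xi]}.
\end{equation}
Let $I_0=[-1,0]$ and $I_j=[-2^j,-2^{j-1}]$ for $j\geq1$. Our main space $Y$ has the norm
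$$
\|f\|_Y=\sup_{j\geq0}\Big(\int_{I_j}\|f(t)\|_t^2\,dt\Big)^{1/2}.
$$
Let $\|m\|_\M$ be the supremum over $t$ of the operator norm of multiplication by $m(t)$ for $\|\cdot\|_t$. This norm is submultiplicative, and $\|mf\|_Y\leq\|m\|_\M\|f\|_Y$. Applying powers of $m$ to the function $1$, we see that $\sup|m|\leq\|m\|_\M$. For $m\in C(\T)$ there is equality, since $m$ acts in each fibre.

Let $\kappa_0\in(0,1/4)$ be a small parameter. We call $f$ \textit{slow} if $\hat f(\xi)=0$ for $|\xi|>\kappa_0$. In this subsection and the next, constants do not depend on $\kappa_0$ unless this is indicated. The slow functions
$$
g^0=\sum_{1\leq n\leq\kappa_0N}\frac{e^{cnt/N}}n\sin\frac{ny}N,\qquad
U^0=-c\sum_{1\leq n\leq\kappa_0N}\frac{e^{cnt/N}}n\cos\frac{ny}N
$$
solve (\ref{CR}). We take
$$
g=\bar g+\varepsilon g^0+g^1,\qquad U=\varepsilon U^0+U^1,\qquad \bar g=\frac L{2\pi N}-\frac1k=O(N^{-1}).
$$
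A tuple $\z=(\varepsilon,g^1,U^1,b,w)$ is \textit{admissible} if $g^1,U^1,b$ are slow, $g^1$ has zero mean, $g^1(0)=0$, and the quantity
$$
|\z|=|\varepsilon|+\|\nabla g^1\|_Y+\|\nabla U^1\|_Y+\|b\|_Y+\|w_t\|_Y+\sum_{j=0}^4\|\partial_y^jw\|_Y
$$
is finite. Here $\nabla=(\partial_t,\partial_y)$.

\begin{lemm}\label{mult}
Let $\z$ be admissible. Then the functions (\ref{list1}) have norm $O(|\z|)$ in $Y$. The functions (\ref{list2}), with $g$ replaced by $g-\bar g$, have norm $O(|\z|)$ in $\M$.
\end{lemm}

\textbf{Proof.} Since $c>4$, (\ref{W}) gives
$$
\|\nabla g^0\|_t^2+\|\nabla U^0\|_t^2\lesssim N^{-1}\sum_{n=1}^Ne^{-4|t|n/N}\lesssim(1+|t|)^{-1}.
$$
The integrals of this function over the $I_j$ are bounded. As $\partial_y$ is bounded on slow functions, the first assertion follows.

By (\ref{W}), $|W(t,\xi)/W(t,\xi-\eta)-1|\leq W(t,\eta)-1$. Commuting the weight with multiplication by $m$ and using Young's inequality, we get
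\begin{equation}\label{M1}
\|m\|_\M\leq\sup_t\Big(|m(t)|_\infty+\sum_\eta|\hat m(t,\eta)|\,(W(t,\eta)-1)\Big).
\end{equation}
In particular, by the Cauchy--Schwarz inequality,
$$
\|m\|_\M\lesssim\sup_t\,(\|m\|_t+\|m_y\|_t).
$$
The functions $\|g_y\|_t^2$, $\|U_y\|_t^2$, $\|w\|_t^2$ and $\|w_{yy}\|_t^2$, as well as the moduli of their time derivatives, have integrals $O(|\z|^2)$ over each $I_j$. For the last one we use
$$
\big|\partial_t\|w_{yy}\|_t^2\big|\lesssim\|w_t\|_t\|w_{yyyy}\|_t+\|w_{yy}\|_t^2.
$$
Hence these four functions are $O(|\z|^2)$ uniformly in $t$. This deals with the whole list (\ref{list2}) except $g-\bar g=\varepsilon g^0+g^1$.

\textit{The function $g^0$.} The partial sums of $\sum n^{-1}\sin nx$ are uniformly bounded, so $|g^0|\lesssim1$ by Abel summation. The sum in (\ref{M1}) is at most
$$
\sum_{n\geq1}\frac{e^{-4|t|n/N}}n\,(e^{2|t|n/N}-1)\leq\sum_{n\geq1}\frac{2|t|}Ne^{-2|t|n/N}\leq1.
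$$
Thus $\|g^0\|_\M\lesssim1$.

\textit{The function $g^1$.} Put $d=\min(1+|t|,N)$. By (\ref{W}), we have $\big|\partial_t\|g^1\|_t\big|\lesssim\|\nabla g^1\|_t$. Integrating from $0$, we get $\|g^1\|_t\lesssim(1+|t|)^{1/2}|\z|$. If $|t|\geq N$, there is $s\in[t-N,t]$ with $\|g^1_y\|_s\lesssim N^{-1/2}|\z|$. Since $g^1$ has zero mean, $\|g^1\|_s\leq N\|g^1_y\|_s$, and we can integrate from $s$ instead. In all cases,
\begin{equation}\label{trace}
\|g^1\|_t\lesssim d^{1/2}|\z|.
\end{equation}
On the other hand,
$$
\frac{W(t,\xi)}{W(t,\eta)W(t,\xi-\eta)}\leq\frac1{1+|t|[\eta]}+\frac1{1+|t|[\xi-\eta]},
$$
and the squares of the right-hand side have sum $O(N/d)$ over $|\eta|\leq\kappa_0$. The Cauchy--Schwarz inequality in the convolution $\hat g^1*\hat f$ therefore gives $\|g^1f\|_t\lesssim d^{-1/2}\|g^1\|_t\|f\|_t$. By (\ref{trace}), $\|g^1\|_\M\lesssim|\z|$. \qed

\begin{lemm}\label{log}
If $U^1$ is slow, then
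$$
\sum_{\xi\neq0}|\hat U^1(0,\xi)|\lesssim\|\nabla U^1\|_Y\log N.
$$
\end{lemm}

\textbf{Proof.} For $\xi\neq0$ we have $\hat U^1(0,\xi)=\int_{-\infty}^0e^{|\xi|t}(\hat U^1_t+|\xi|\hat U^1)\,dt$. Moreover,
$$
N^{-1}\sum_{0<|\xi|\leq\kappa_0}e^{2|\xi|t}\lesssim(1+|t|)^{-1}e^{-|t|/N}.
$$
So the sum in question is at most
$$
C\int_{-\infty}^0(1+|t|)^{-1/2}e^{-|t|/(2N)}\|\nabla U^1\|_t\,dt\lesssim\|\nabla U^1\|_Y\sum_{j\geq0}e^{-2^j/(4N)}.
$$
The last sum is $O(\log N)$. \qed

\subsection{The linear problem}

\begin{lemm}\label{blocks}
Let $T$ act in the fibre $\kappa$ as an operator $T_\kappa$ on functions of $t\leq0$ with values in $L_2(\T)$. Assume that each $e^{-\mu|\kappa|t}\,T_\kappa\,e^{\mu|\kappa|t}$ has norm at most $K$ in $L_2(dt)$, and is given off the diagonal by a kernel of norm at most
$$
K|t-s|^{-1}(1+|\kappa||t-s|)^{-1}.
$$
Then $\|Tf\|_Y\lesssim K\|f\|_Y$.
\end{lemm}

\textbf{Proof.} Consider the part of $T$ acting from $I_j$ to $I_i$. The remaining ratio of weights is $(1+|\kappa t|)/(1+|\kappa s|)$. If $|i-j|\leq1$, both its terms are comparable to the same constant, and this part has norm $O(K)$. Otherwise the ratio is at most $1+|\kappa||t-s|$, so the weighted kernel is $O(K2^{-\max(i,j)})$ and the norm is $O(K2^{-|i-j|/2})$. These bounds are uniform in $\kappa$, and we can sum them over $j$. \qed

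\medskip
We apply this lemma to two model problems.

\textbf{(a) The Cauchy--Riemann system.} For slow $f_1,f_2\in Y$, the problem
$$
g^1_t-U^1_y=f_1,\qquad U^1_t+c^2g^1_y=f_2,\qquad g^1(0)=0
$$
has a slow solution, linear in the data, such that
$$
\|\nabla g^1\|_Y+\|\nabla U^1\|_Y\lesssim\|f_1\|_Y+\|f_2\|_Y.
$$
Indeed, for $\xi=0$ we integrate from $t=0$. For $\xi\neq0$, the functions $p_\pm=c\hat g^1\pm i\,\mathrm{sgn}(\xi)\hat U^1$ must solve $\dot p_\pm=\pm c|\xi|p_\pm+h_\pm$, where $h_\pm=c\hat f_1\pm i\,\mathrm{sgn}(\xi)\hat f_2$. We take
\begin{align*}
p_-(t)&=\int_{-\infty}^te^{-c|\xi|(t-s)}h_-(s)\,ds,\\
p_+(t)&=-e^{c|\xi|t}p_-(0)-\int_t^0e^{c|\xi|(t-s)}h_+(s)\,ds.
\end{align*}
The kernels which express $\xi p_\pm$ through $h_\pm$ are $O(|\xi|e^{-c|\xi||t-s|})$. As $c>\mu$, Lemma~\ref{blocks} bounds the space derivatives. The equations then bound the time derivatives.

\textbf{(b) Equations with a dichotomy.} Let $B$ generate an analytic semigroup in a Hilbert space and have no spectrum on $i\R$. Then $\dot w=Bw+f$ is solved by convolution with a Green function $\Gamma$, and
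$$
\|\Gamma(r)\|+|r|\,\|B\Gamma(r)\|\leq Ke^{-|r|/K}
$$
for some $K$ \cite{Lun}. The map $f\mapsto Bw$ is bounded in $L_2(dt)$ by Plancherel's theorem, since $B(i\omega-B)^{-1}$ is bounded for $\omega\in\R$. By Lemma~\ref{gap}, this applies to the following families, with constants which are uniform by compactness:
\begin{itemize}
\item $B=\Lop_0|_E-\mu|\kappa|$, for $\kappa$ in a fixed neighbourhood of $0$;
\item $B=\Lop_\kappa-\mu|\kappa|$, for $\kappa_0\leq|\kappa|\leq1/2$.
\end{itemize}
In both cases $\|Bw\|$ is equivalent to the $H^4$ norm. We extend $f$ by zero for $t>0$. Then Lemma~\ref{blocks} gives, in the corresponding fibres, solutions of $w_t=\Lop_0|_Ew+f$ and $w_t=\Lop_\kappa w+f$ such that
$$
\|w_t\|_Y+\sum_{j=0}^4\|\partial_y^jw\|_Y\leq C\|f\|_Y.
$$
The constant depends on $\kappa_0$ only in the second case.

\begin{lemm}\label{linear}
Let $\kappa_0$ be small enough. For $\varepsilon\in\R$ and $F\in Y$ there is an admissible $\z=\z(\varepsilon,F)$, linear in $(\varepsilon,F)$, which solves (\ref{E1}) and (\ref{E3}) with $\Nl$ replaced by $F$. It satisfies
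$$
|\z|\leq C(\kappa_0)(|\varepsilon|+\|F\|_Y),\qquad \|\nabla U^1\|_Y\leq C(\kappa_0|\varepsilon|+\|F\|_Y).
$$
\end{lemm}

\textbf{Proof.} The system does not couple different fibres. For $|\kappa|>\kappa_0$ it reduces to $w_t=\Lop_\kappa w+F$, which is solved in (b). So we may assume that all functions have only fibres with $|\kappa|\leq\kappa_0$. Letting $\Lop_0$ act in each fibre, we write the system as
\begin{align}\label{L1}
&g_t-U_y=f_1,\\ \label{L2}
&U_t+w_t-\Lop_0w+k\bar u'b+A_0g_t+A_1g_y+B_1U_y=f_2,\\ \label{L3}
&f_1=-b_y,\quad f_2=F+(\Lop-\Lop_0)w-\sum_{j=2}^4\big(A_j\partial_y^jg+B_j\partial_y^jU\big).
\end{align}

First we solve (\ref{L1}--\ref{L2}) for given $f_1,f_2\in Y$, where $f_1$ is slow and has zero mean. We require all fibres of $w$ to lie in $E$. By (\ref{means}), taking the mean of (\ref{L2}) in each fibre gives
$$
U_t+c^2g_y=\sum_\kappa e^{i\kappa y}\langle(f_2)_\kappa\rangle.
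$$
Since $(g^0,U^0)$ solves (\ref{CR}), this equation and (\ref{L1}) form problem (a) for $(g^1,U^1)$. Once it is solved, each fibre of
$$
f_2-U_t-A_0g_t-A_1g_y-B_1U_y
$$
has zero mean. This function can therefore be written as $k\bar u'b+f_3$, where $b$ is slow and the fibres of $f_3$ lie in $E$. It remains to solve $w_t=\Lop_0w+f_3$ by (b). We get
$$
\|\nabla U^1\|_Y\lesssim\|f_1\|_Y+\|f_2\|_Y,\qquad |\z|\lesssim|\varepsilon|+\|f_1\|_Y+\|f_2\|_Y.
$$

Now we turn to (\ref{L3}). The operator $\partial_y$ has norm at most $\kappa_0$ on slow functions, and $\Lop_\kappa-\Lop_0:H^4\to L_2$ has norm $O(\kappa_0)$. Thus, apart from $F$, the right-hand sides in (\ref{L3}) have norm $O(\kappa_0|\z|)$ in $Y$. For small $\kappa_0$, a Neumann series gives a solution of (\ref{L3}) with
$$
\|f_1\|_Y+\|f_2\|_Y\lesssim\kappa_0|\varepsilon|+\|F\|_Y.
$$
Both estimates follow. The system has real coefficients, so for real data we may take real parts. \qed

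\subsection{Proof of Theorem~\ref{low}}
By Lemmas~\ref{log} and~\ref{linear}, there is a constant $C_*$ independent of $\kappa_0$ such that
\begin{equation}\label{U1}
\sum_{\xi\neq0}|\hat U^1(0,\xi)|\leq C_*(\kappa_0|\varepsilon|+\|F\|_Y)\log N.
\end{equation}
We fix $\kappa_0\leq1/C_*$ for which Lemma~\ref{linear} holds. Let $\varepsilon>0$ be small, and let $L$ be so large that $|\bar g|\leq\varepsilon$.

For $\|F\|_Y\leq\varepsilon$, let $\Nl(F)$ be the right-hand side of (\ref{E3}) evaluated at $\z(\varepsilon,F)$. Consider one of the terms (\ref{terms}). By Lemmas~\ref{mult} and~\ref{linear}, the factors $m_i\in\M$ and $\zeta\in Y$ have norm $O(\varepsilon)$, and they are affine functions of $F$ with Lipschitz constant $O(1)$. The coefficient is a series $\alpha=\sum\alpha_n(y)g^n$ with $|\alpha_n|_\infty\leq C^{n+1}$, so for small $\varepsilon$ it is bounded and Lipschitz in $\M$. Therefore
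$$
\|\Nl(F)\|_Y\lesssim\varepsilon^2,\qquad \|\Nl(F)-\Nl(F')\|_Y\lesssim\varepsilon\|F-F'\|_Y,
$$
uniformly in $N$. For a small enough absolute constant $\varepsilon$, the map $\Nl$ is thus a contraction of this ball. Its fixed point $F$ gives a solution of (\ref{E1}--\ref{E2}). Decreasing $\varepsilon$ if necessary, we also have
$$
C_*\|F\|_Y\leq\varepsilon,\qquad |g|\leq1/2,\qquad \osc\big(v(y,g)+w\big)\leq1.
$$

By (\ref{E1}), there is a map $X$ as in (\ref{ans}). For each $t$ it is a diffeomorphism of $\R$, and
$$
X(t,y+2\pi N)-X(t,y)=2\pi N(k^{-1}+\bar g)=L.
$$
Up to a fixed linear function, $X$ is a trigonometric polynomial in $y$ whose coefficients are locally $H^1$ in time. Hence (\ref{ans}) defines an $L$-periodic function $u$, with $u_t$ and $u_{xxxx}$ locally square integrable, which solves the equation in (\ref{KS}) for $t\leq0$.

Its mean value $u_*$ does not depend on time. We replace $u$ by $u(t,x+u_*t)-u_*$, which is a zero mean solution with the same oscillation. Then
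\begin{equation}\label{osc}
\tfrac12\big(\osc U(t)-1\big)\leq|u(t)|_\infty\leq\osc U(t)+1,\quad t\leq0.
\end{equation}

We saw in the proof of Lemma~\ref{mult} that $\|U_y\|_t$ is bounded. As $t\to-\infty$, the weight tends to infinity at each nonzero frequency of $U$. So $\osc U(t)\to0$, and $\limsup_{t\to-\infty}|u(t)|_\infty\leq1$. We continue $u$ to $t>0$ as the solution of the Cauchy problem. By Theorem~\ref{up}, it is bounded for $t\in\R$.

Finally, $\osc U(0)$ is at least the distance from $U(0,0)$ to the mean of $U(0)$. By the definition of $U^0$ and (\ref{U1}),
$$
\osc U(0)\geq c\,\varepsilon\log(\kappa_0N)-2\varepsilon\log N\geq2\varepsilon\log N-C,
$$
since $c>4$. As $N\sim L$, (\ref{osc}) gives $|u(0)|_\infty\gtrsim\log L$ for large $L$. \qed

\end{document}
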